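\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{mythm}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Pont}{Pont}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Converses to Bott's vanishing theorem for Lie pairs and foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

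\begin{abstract}
If $B$ is a subalgebroid of codimension $q$ of a Lie algebroid $A$, then the $A$-Pontryagin ring of $A/B$ vanishes above degree $2q$. This paper shows, for every $q$, that there are no other universal relations between the Pontryagin classes of $A/B$.

For the normal bundles of foliations, the same converse is a classical question. It is proved here in every codimension for foliations of class $C^2$. For smooth foliations it is proved for $q\leq 5$ and $q=7,9,11$, and in all degrees up to $12q/7$ for arbitrary $q$; the previously known range was $q+2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Bott \cite{Bott70} discovered that the real Pontryagin ring of the normal bundle of a foliation of codimension $q$ is zero above degree $2q$. Jotz Lean \cite{JL19} extended this to the Pontryagin classes that Fernandes \cite{Fernandes02} defined in Lie algebroid cohomology, and deduced obstructions to the existence of ideals in Lie algebroids. Call $(A,B)$ a \textbf{Lie pair of codimension $q$} if $B$ is a subalgebroid of corank $q$ of the Lie algebroid $A$, over the same base.

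\begin{thm}[{\cite[Theorem 3.1]{JL19}}]
Let $(A,B)$ be a Lie pair of codimension $q$, and let $E$ be a vector bundle with a flat $B$-connection. Then $\Pont^l_A(E)\subseteq H^l(A)$ is zero for $l>2q$.
\end{thm}

This theorem gives relations between characteristic classes, but it does not say whether there are more. If $E$ may be chosen freely, elementary examples show that there are none (Example \ref{ex:poincare}). The obstructions to subalgebroids, ideals and foliations, however, come from $E=A/B$ with its Bott connection, and this case is the subject of the present paper.

\subsection*{The converse for Lie pairs}
Let $\cP_q=\R[p_1,\ldots,p_{\lfloor q/2\rfloor}]$, with $\deg p_i=4i$, be the Pontryagin ring of $BO(q)$. Let $\cP_q^{>2q}$ be the ideal spanned by the monomials of degree greater than $2q$. The first result turns the vanishing theorem into an exact description of the universal relations.

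\begin{mythm}\label{thm:pairs}
For every $q\geq1$ there is a smooth Lie pair $(A,B)$ of codimension $q$ such that the kernel of
\[
\cP_q\to H^\bullet(A),\qquad P\mapsto P(A/B),
\]
is exactly $\cP_q^{>2q}$. Hence $P(A/B)$ vanishes for all Lie pairs of codimension $q$ if and only if $P\in\cP_q^{>2q}$.
\end{mythm}

In these examples $B\subseteq A\subseteq TM$ are involutive subbundles over a non-compact manifold. As a consequence, the bound of \cite{JL19} for infinitesimal ideal systems is optimal as well (Corollary \ref{cor:ideals}). It is classical that there are no further relations in the Gelfand--Fuks cohomology of formal vector fields, see \cite{Haefliger79}, but that statement concerns an infinite dimensional Lie algebra and provides no examples.

\subsection*{The converse for foliations}
Let $B\Gamma^r_q$ be Haefliger's classifying space for $C^r$ foliations of codimension $q$. For $A=TM$, the question is whether
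\begin{equation}\label{eq:nu}
\cP_q\to H^\bullet(B\Gamma^r_q;\R)
\end{equation}
is injective in degrees up to $2q$. It appears as a classical open question in the problem list \cite[\S9]{NY25}. A positive answer would follow from the Haefliger--Thurston conjecture, for which see \cite{Nariman22}.

The following is known. Thurston's connectivity theorem \cite{Thurston74} gives injectivity in degrees up to $q+2$. Lawson \cite{Lawson74} deduced that $p_1^k\neq0$ in codimension $2k$. Hurder \cite{Hurder24} proved that the monomials $\prod p_i^{n_i}$ with $\sum(4i-2)n_i\leq q$ are linearly independent. These results detect $p_k$ modulo decomposables in codimension $4k-2$, whereas Bott's theorem allows codimension $2k$. In class $C^2$, Tsuboi's connectivity results \cite{Tsuboi85} extend the range of degrees to roughly $4q/3$.

Bott's theorem holds for $r\geq2$ and fails for $r=1$ \cite{Tsuboi89}. The second result answers the question completely in class $C^2$.

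\begin{mythm}\label{thm:C2}
For $r=2$ and every $q\geq1$, the kernel of \eqref{eq:nu} is exactly $\cP_q^{>2q}$. In particular, every non-zero Pontryagin polynomial of degree at most $2q$ is non-zero on the normal bundle of some $C^2$ foliation of codimension $q$.
\end{mythm}

Let $s_k$ be the $k$-th Newton polynomial in the Pontryagin classes. It is a non-zero multiple of the Pontryagin character of degree $4k$, and a non-zero multiple of $p_k$ modulo decomposables.

\begin{mythm}\label{thm:smooth}
Let $r=\infty$.
\begin{enumerate}
\item The class $s_k$ is non-zero in codimension $2k+1$ for all $k\geq 1$, and $s_2$ is non-zero in codimension $4$.
\item The map \eqref{eq:nu} is injective in degree $4k$ whenever $q\geq 2k+\lfloor k/3\rfloor$.
\end{enumerate}
Hence \eqref{eq:nu} is injective in all degrees up to $12q/7$, and its kernel is exactly $\cP_q^{>2q}$ for $q\leq5$ and for $q=7,9,11$.
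\end{mythm}

The three theorems rest on one construction. For $q=2k$, a family of $q-1$ commuting rotation fields on $\R^q$ defines a framed cycle of dimension $2q-1$, which has a filling with non-zero relative $s_k$-number. A second filling with number zero would complete it to a cycle detecting $s_k$. Theorems \ref{thm:C2} and \ref{thm:smooth} are proved by finding second fillings, except in codimension four, where a variant of the construction is used. For Theorem \ref{thm:pairs}, the rotation is degenerated to a shear. The angular speed is then the square root of the deformation parameter, and this is incompatible with the existence of a smooth primitive.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects the background on Pontryagin numbers and Haefliger structures. Section \ref{sec:cycles} constructs the cycle and its first filling. Sections \ref{sec:pairs}, \ref{sec:C2} and \ref{sec:smooth} prove Theorems \ref{thm:pairs}, \ref{thm:C2} and \ref{thm:smooth}, respectively, and are independent of each other apart from one group action defined in \S\ref{sec:shear}.

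\subsection*{Outlook}
For \emph{smooth foliations} the full converse is not proved here when $q=6,8,10$ or $q\geq12$. By Corollary \ref{cor:criterion}, it would follow in all codimensions from the vanishing of one explicit homology class for each even $q$.

\section{Preliminaries}\label{sec:prelim}

This section fixes the conventions and reduces the theorems to statements on the classes $s_k$. Homology has rational coefficients and cohomology has real coefficients, unless others are shown.

\subsection{Pontryagin numbers and currents}
The class $s_k$ has degree $4k$, it is additive under direct sums, and $s_k(\nu)=e(\nu)^{2k}$ for an oriented plane bundle $\nu$. The products $s_I=s_{i_1}\cdots s_{i_l}$, for the partitions $I$ of $k$, form a basis of the Pontryagin polynomials of degree $4k$. All of them lie in $\cP_q$ if $2k\leq q$.

The $A$-Pontryagin forms of a vector bundle can be obtained by pulling back the Pontryagin forms of an ordinary connection along the anchor \cite{Fernandes02}. A \textbf{closed current} of degree $n$ for $A$ is a continuous linear functional on the Fr\'echet space $\Omega^n(A)$ that vanishes on exact forms. The tensor product of closed currents for $A$ and $A'$ is a closed current for $A\times A'$, because the decomposable forms span a dense subspace.

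In the next lemma, which is Thom's argument (see \cite[\S16]{MiSt74}), the cycles are either all homology classes or all closed currents.

\begin{lemma}\label{lem:thom}
For $1\leq j\leq k$, let $E_j$ be a vector bundle and let $C_j$ be a cycle of degree $4j$ on its base with $C_j(s_j(E_j))\neq0$. Let $P\neq0$ be a Pontryagin polynomial of degree $4k$. Then there is a partition $I=(i_1,\ldots,i_l)$ of $k$ such that $P(E_{i_1}\times\cdots\times E_{i_l})$ is non-zero on $C_{i_1}\times\cdots\times C_{i_l}$.
\end{lemma}

\begin{proof}
By additivity, $s_J$ vanishes on this product unless $J$ refines $I$, and it does not vanish for $J=I$. Write $P=\sum a_Js_J$ and take $I$ of maximal length with $a_I\neq0$.
\end{proof}

\begin{example}\label{ex:poincare}
On $T^{2j}\times T^{2j}$, consider the Poincar\'e line bundle, with Chern form $\sum dx_i\wedge dt_i$. It is flat along the foliation of codimension $2j$ by the tori $x=\mathrm{const}$, and its class $s_j=c_1^{2j}$ is non-zero. By Lemma \ref{lem:thom}, no polynomial $P\neq0$ of degree at most $2q$ vanishes on all bundles that are flat along a foliation of codimension $q$. The normal bundles of these foliations are trivial.
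\end{example}

\subsection{Haefliger structures}\label{sec:haefliger}
A \textbf{$\Gamma^r_q$-structure} on a space is given by an open cover, continuous local maps $\phi_\alpha$ to $\R^q$, and a cocycle $g_{\alpha\beta}$ of germs of $C^r$ diffeomorphisms with $\phi_\alpha=g_{\alpha\beta}\circ\phi_\beta$. The derivatives of the $g_{\alpha\beta}$ define its normal bundle. A homotopy is a structure on the product with $[0,1]$. The following facts are due to Haefliger \cite{Haefliger71}.
\begin{enumerate}
\item[(H1)] Structures are classified up to homotopy by $B\Gamma^r_q$. Structures with framed normal bundle are classified by the homotopy fibre $F\Gamma^r_q$ of $B\Gamma^r_q\to BO(q)$.
\item[(H2)] On a manifold, the local maps can be made $C^r$ by a homotopy, relative to any closed set near which they are $C^r$ already.
\item[(H3)] A structure with $C^r$ local maps on a manifold $X$ is induced, via the zero section, by a $C^r$ foliation on a neighbourhood of $X$ in the normal bundle. The foliation has the same transition maps as the structure.
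\end{enumerate}
Finite complexes are homotopy equivalent to open manifolds, so every non-zero class in $H^\bullet(B\Gamma_q^r)$ is non-zero on some foliated manifold. Products of structures add the codimensions. In particular, the product with a point of $\R^{q'-q}$ defines maps $B\Gamma^r_q\to B\Gamma^r_{q'}$ and $F\Gamma^r_q\to F\Gamma^r_{q'}$ for $q'\geq q$.

Let $W$ be a compact oriented $4k$-manifold with a structure that is framed along $\partial W$. The framing defines a relative class $s_k\in H^{4k}(W,\partial W)$, whose value on the fundamental class is written $s_k[W]$. It is zero if the framing extends over $W$.

\section{Cycles defined by commuting vector fields}\label{sec:cycles}

This section constructs the cycle on which all the proofs are based. From now on
\[
q=2k\geq2,\qquad m=q-2,\qquad d=q-1,
\]
except in the final deductions of the three theorems. Points of $\R^q=\R^m\times\C$ are written $(x,z)$.

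\subsection{Systems and their cycles}
Choose a smooth function $\kappa$ on $[0,\infty)$ that vanishes on $[0,3]$, has positive derivative on $(3,\infty)$ and is unbounded. Set
\[
S=\{(x,z,w)\in\R^q\times\R\mid |x|^2+w^2+\kappa(|z|)=1\},\qquad Q=\{|x|<1,\ |z|<3\}\subseteq\R^q .
\]
Then $S$ is a closed oriented hypersurface. The projection $\pi\colon S\to\R^q$ has two sheets over $Q$; let $S^+$ be the one with $w>0$. Set $T=\R^d/\Z^d$ and $Y=T\times S$, so that $\dim Y=2q-1$.

A \textbf{system} of class $C^r$ is a $d$-tuple $\xi=(\xi_1,\ldots,\xi_d)$ of commuting $C^r$ vector fields with compact support in $Q$. Lift these fields to $S^+$ and extend them by zero to $S$. The local maps
\[
(t,y)\mapsto\pi\Bigl(\exp\bigl(-\textstyle\sum t_i\xi_i\bigr)y\Bigr),
\]
for local real lifts of the $t_i$, define a $\Gamma^r_q$-structure $Y(\xi)$ on $Y$. On $T\times S^+$ it is the foliation spanned by the fields $\partial_{t_i}+\xi_i$, and away from the supports it is induced by the map $\pi$. The standard basis of $\R^q$ frames its normal bundle, so there is a class
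\[
[\xi]\in H_{2q-1}(F\Gamma^r_q).
\]
Note that $[0]=0$, since $Y(0)$ is induced by a map to $\R^q$.

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item $[n\xi]=n^d[\xi]$ for all integers $n\geq1$.
\item If the systems $\xi$ and $\xi'$ have disjoint supports, then $[\xi+\xi']=[\xi]+[\xi']$.
\item Let $\varphi_s$ be an isotopy of $\R^q$, starting at the identity, that is covered by an isotopy of $S$ preserving $S^+$. Then $Y(\varphi_{1*}\xi)$ and $Y(\xi)$ are isomorphic, with homotopic framings. This applies to isotopies with compact support in $Q$.
\item If $\xi_i'$ has compact support in $Q$ and commutes with all the fields of $\xi$, then $Y(\ldots,\xi_i+\xi_i',\ldots)$ is framed bordant to $Y(\ldots,\xi_i,\ldots)\sqcup Y(\ldots,\xi_i',\ldots)$.
\end{enumerate}
In (3) and (4), the bordisms depend smoothly on parameters if the data do.
\end{lemma}

\begin{proof}
(1) The structure $Y(n\xi)$ is the pull-back of $Y(\xi)$ under $t\mapsto nt$.

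(2) Choose disjoint compact domains $K,K'\subseteq S^+$ with the two supports in their interiors. Form a space $S'$ by attaching second copies of $K$ and $K'$ to $S$ along their boundaries. Then $T\times S'$ has a framed structure, given by $\xi$ and $\xi'$ on the first copies and by $0$ elsewhere. It contains $Y(\xi+\xi')$, $Y(\xi)$, $Y(\xi')$ and $Y(0)$, and the sum of the first and last of these cycles equals the sum of the other two.

(3) The lift of $\varphi_1$ pulls back the local maps of $Y(\varphi_{1*}\xi)$ to those of $Y(\xi)$, composed with $\varphi_1$. The framings differ by $D\varphi_1\circ\pi$, which is homotopic to the identity matrix. An isotopy supported in $Q$ is lifted to both sheets.

(4) Replace the $i$-th circle of $T$ by a pair of pants, and $t_i\xi_i$ by $\tau\xi_i+\tau'\xi_i'$. Here $\tau$ and $\tau'$ are local primitives of two closed $1$-forms that equal $(dt,dt)$, $(dt,0)$ and $(0,dt)$ near the three boundary circles.
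\end{proof}

\subsection{The rotation system}
Fix $0<\varepsilon<1/\sqrt d$ and a smooth function $\beta\colon\R\to[0,1]$ that equals $0$ on $(-\infty,-\varepsilon]$ and $1$ on $[\varepsilon,\infty)$. On the unit sphere $S^m\subseteq\R^d$ set $f_i(y)=\beta(y_i)$, for $i=1,\ldots,d$. These functions all vanish near the point $-(1,\ldots,1)/\sqrt d$. Therefore $S^m$ can be identified with
\[
\Sigma=S\cap\{z=0\}=\{|x|^2+w^2=1\}
\]
in such a way that their supports lie in $\{w>0\}$. Then the $f_i$ are also functions of $x$, with compact support in $\{|x|<1\}$.

Let $\partial_\theta$ generate the rotations $z\mapsto e^{2\pi is}z$. Choose a smooth function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The \textbf{rotation system} $\zeta$ is given by
\[
\zeta_i=f_i(x)\,\chi(|z|)\,\partial_\theta,\qquad i=1,\ldots,d.
\]
These fields commute because their coefficients are invariant under $\partial_\theta$.

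Near $z=0$, the structure $Y(\zeta)$ is that of a complex line bundle over $T\times\Sigma$ that is flat along $T$. The next lemma fills in this line bundle.

\begin{lemma}\label{lem:V}
There are a compact oriented $2d$-manifold $V$ with $\partial V=T\times\Sigma$, a smooth map $p\colon V\to\Sigma$ extending the projection, and a Hermitian line bundle $L\to V$ with a unit section $\sigma$ over $\partial V$, with the following properties.
\begin{enumerate}
\item $L$ has local unit frames whose transition functions are of the form $\exp(2\pi i\sum n_jf_j\circ p)$ with $n_j\in\Z$. Over $\partial V$ these frames are $\exp(2\pi i\sum t_jf_j)\,\sigma$.
\item The Chern number relative to $\sigma$ is $c_1(L)^d[V,\partial V]=\pm d!$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use cylindrical coordinates $(t_j,y_j)\in\R/\Z\times[-2,2]$ on the factors of $(S^2)^d$. Set $V=\{|y|\geq1\}$ and $p=y/|y|$. On the $j$-th factor, take a line bundle of degree $\pm1$ with a unit section $\sigma_j$ over $\{y_j<2\}$ such that $e^{2\pi it_j}\sigma_j$ extends over the pole $y_j=2$. Let $L$ and $\sigma$ be the tensor products of these bundles and sections.

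Since $|y|\leq2\sqrt d$, the function $f_j\circ p$ is identically $1$ near $\{y_j=2\}$ and identically $0$ near $\{y_j=-2\}$. Hence the local frames $\exp(2\pi i\sum t_jf_j\circ p)\,\sigma$ extend over the poles. This proves (1). The section $\sigma$ is defined on all of $\{|y|\leq1\}$. Therefore the relative number in (2) equals $c_1(L)^d[(S^2)^d]=\pm d!$.
\end{proof}

\subsection{A filling with non-zero Pontryagin number}
An \textbf{$\mathcal R$-structure} is a $\Gamma^\infty_q$-structure whose transition germs have the form
\[
(x,z)\mapsto\bigl(x,e^{2\pi i\phi(x,|z|)}z\bigr).
\]
In its normal bundle, $\nu=\ker dx$ is an oriented plane bundle with trivialised quotient. The field $\partial_\theta$ defines a section of $\nu$ that vanishes exactly where $z=0$. Away from that set, this section determines a framing up to homotopy, the \textbf{polar framing}.

The next lemma uses the familiar device of realising a translation by a flow that is stationary on a half-line; compare \cite{Tsuboi81}.

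\begin{lemma}\label{lem:flow}
An $\mathcal R$-structure on a compact manifold $X$ on which $z$ never vanishes is homotopic, with its polar framing, to a constant framed structure.
\end{lemma}

\begin{proof}
Use $b=(x,|z|)$ and a real angular coordinate as transverse coordinates. The structure then consists of a map $b\colon X\to\R^{d}$ and local real functions with $\theta_\alpha=\theta_\beta+\phi_{\alpha\beta}(b)$. The germs $\phi_{\alpha\beta}$ form a cocycle modulo $\Z$, and these equations show that they form a real cocycle.

Let $\Phi$ be the flow of a bounded smooth vector field on $\R$ that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. In the coordinate $\tau=\Phi_\theta(1)\in(0,\infty)$, the transition germs are
\[
(b,\tau)\mapsto\bigl(b,\Phi_{\phi_{\alpha\beta}(b)}(\tau)\bigr),
\]
and this formula makes sense for all $\tau\in\R$. It defines a bundle over $X$ with fibre $\R$, each section of which gives a $\Gamma_q^\infty$-structure. The fibre is contractible, so the given section is homotopic to the section $\tau=-1$. Along the latter all transition germs are the identity. The structure is then induced by the map $(b,-1)\colon X\to\R^q$, which is homotopic to a constant. All the derivatives above are triangular with positive diagonal, so the framing is carried along.
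\end{proof}

\begin{proposition}\label{prop:W}
There is a compact oriented $2q$-manifold $W$ with a $\Gamma^\infty_q$-structure whose boundary consists of $N\geq1$ copies of the framed structure $Y(\zeta)$, and such that $s_k[W]=\pm N\,d!$.
\end{proposition}

\begin{proof}
The structure $Y(\zeta)$ is an $\mathcal R$-structure, and its framing trivialises $\nu$. Let $D(L)\to V$ be the disc bundle of radius $1/2$. It has an $\mathcal R$-structure whose local maps are $x\circ p$ and the fibre coordinates in the frames of Lemma \ref{lem:V}. Indeed, near each point of $\Sigma$ the $f_j$ are given either by the functions $f_j(x)$ or by $0$. Over $\partial V$, this structure is the restriction of $Y(\zeta)$ to the tube $T\times\Sigma\times\{|z|\leq1/2\}$.

Attach $D(L)$ to $Y\times[0,1]$ along this tube in $Y\times\{1\}$. This gives an oriented bordism, with an $\mathcal R$-structure, from $Y$ to a closed manifold $Y'$ on which $z\neq0$. By Lemma \ref{lem:flow}, a collar can be added to $Y'$ at whose far end the structure is constant. The oriented bordism group in dimension $4k-1$ is finite \cite{MiSt74}, so $N$ copies of $Y'$ bound for some $N\geq1$. Cap off $N$ copies of the bordism with the constant structure, and call the result $W$.

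The polar framing extends over the collars and the cap. Hence the normal bundle of $W$ is $\nu\oplus\R^m$, for a plane bundle $\nu$ that is trivialised over $\partial W$ and has a section vanishing transversally along $N$ copies of $V$. On each copy, $\nu$ restricts to $L$ and the boundary trivialisation to $\sigma$. Let $e\in H^2(W,\partial W)$ be the relative Euler class of $\nu$. Its image in $H^2(W)$ is dual to the zero set, so
\[
s_k[W]=e^{d+1}[W,\partial W]=\pm N\,c_1(L)^d[V,\partial V]=\pm N\,d!.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:criterion}
If $[\zeta]$ maps to zero in $H_{2q-1}(F\Gamma^r_{q'})$ for some $r$ and some $q'\geq q$, then $s_k\neq0$ in $H^{4k}(B\Gamma^r_{q'})$.
\end{corollary}

\begin{proof}
The class of $W$ in $H_{2q}(B\Gamma^r_{q'},F\Gamma^r_{q'})$ has boundary $N[\zeta]=0$. It therefore comes from $H_{2q}(B\Gamma^r_{q'})$, and $s_k$ takes the value $s_k[W]$ on any preimage.
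\end{proof}

\section{The converse for Lie pairs}\label{sec:pairs}

This section proves Theorem \ref{thm:pairs}. The cycle $Y(\zeta)$ is placed in a one-parameter family, and the parameter becomes the coordinate transverse to the leaves of $A$.

\subsection{Degenerating the rotation to a shear}\label{sec:shear}
Let $\Psi$ be the flow of a smooth vector field $\psi(r)\partial_r$ on $[0,\infty)$, with $\psi(r)=r$ near $0$, $\psi>0$ on $(0,1)$ and $\psi=0$ on $[1,\infty)$. For $g\in\SL_2(\R)$, $r\geq0$ and a unit vector $v\in\R^2=\C$, set
\begin{equation}\label{eq:action}
g\cdot(rv)=\Psi_{\log|gv|}(r)\,\frac{gv}{|gv|}.
\end{equation}
This is a smooth action, linear near the origin, in which $\SO(2)$ acts by the usual rotations. It preserves the unit disc, and it preserves $|z|$ outside of that disc. Hence it preserves $\chi(|z|)$, and it acts on $S$ preserving $S^+$.

For $u\in\R$, let $v_u$ be the vector field that generates the action of the one-parameter group $\exp(sH_u)$, where
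\[
H_u=2\pi\begin{pmatrix}0&-u\\1&0\end{pmatrix}.
\]
Define the system $\zeta^u$ by $\zeta^u_i=f_i(x)\chi(|z|)v_u$, and write $Y_u=Y(\zeta^u)$. Then $\zeta^1=\zeta$. Conjugation by $\diag(c,c^{-1})$ takes $H_u$ to $c^{-2}H_{c^4u}$. Lemma \ref{lem:rules}(3) therefore gives
\begin{equation}\label{eq:conj}
Y_u\cong Y(2\zeta^{u/4})\quad(u\in\R),\qquad\qquad Y_{\lambda^2}\cong Y(\lambda\zeta)\quad(\lambda>0).
\end{equation}

A \textbf{family} on a manifold $R$ over an interval $I$ is a smooth structure of codimension $q+1$ on $R\times I$ whose local maps and transition germs preserve the coordinate $u\in I$. Its members are the $\Gamma_q^\infty$-structures $R_u$. Families are taken to be products in a collar of $\partial R$. In the next lemma, integer coefficients count oriented copies.

\begin{lemma}\label{lem:relations}
There are compact oriented $2q$-manifolds $R$ and $R'$, with families over $\R$ and $(0,\infty)$ respectively, and integers $n_0,\ldots,n_d$, such that
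\begin{align*}
\partial R_u&=Y_u-2^d\,Y_{u/4}, & s_k[R_u]&=0,\\
\partial R'_\lambda&=\textstyle\sum_{j=0}^d n_j\,Y_{(\lambda+j)^2}, & s_k[R'_\lambda]&\neq0.
\end{align*}
\end{lemma}

\begin{proof}
A framed family $R$ is obtained from the first isomorphism in \eqref{eq:conj} by applying Lemma \ref{lem:rules}(4) to each entry of $2\zeta^{u/4}$.

For $J\subseteq\{1,\ldots,d\}$, let $\zeta^{J,\lambda}$ be the system with entries $\zeta_i$ for $i\in J$ and $\lambda\zeta_i$ for $i\notin J$. By \eqref{eq:conj} and Lemma \ref{lem:rules}(4), the family $Y_{(\lambda+j)^2}$ is framed bordant to $\sum_Jj^{|J|}\,Y(\zeta^{J,\lambda})$, where $0^0=1$. The sum $\sum_j(-1)^{d-j}\binom dj j^l$ equals $0$ for $0\leq l<d$ and $d!$ for $l=d$. Cancelling oppositely oriented copies by cylinders gives a framed bordism of families
\[
\sum_{j=0}^d(-1)^{d-j}\binom dj\,Y_{(\lambda+j)^2}\ \sim\ d!\,Y(\zeta),
\]
whose right-hand side does not depend on $\lambda$. Take $N$ copies of this bordism, and cap them off with $d!$ copies of the constant family $W$ of Proposition \ref{prop:W}, made smooth by (H2).
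\end{proof}

\begin{lemma}\label{lem:operator}
The operator $(\Delta\phi)(u)=\phi(u)-2^d\phi(u/4)$ on $C^\infty(\R)$ has a continuous inverse.
\end{lemma}

\begin{proof}
The space $C^\infty(\R)$ is the topological direct sum of $u^kC^\infty(\R)$ and the polynomials of degree less than $k$. One has $\Delta u^j=(1-2^{d-2j})u^j$, and this is non-zero because $d$ is odd. Since $d=2k-1$, also
\[
\Delta(u^k\phi)=u^k\bigl(\phi(u)-\tfrac12\phi(u/4)\bigr).
\]
On this summand the inverse is $u^k\phi\mapsto u^k\sum_{l\geq0}2^{-l}\phi(u/4^l)$.
\end{proof}

\subsection{Construction of the Lie pair}

\begin{proposition}\label{prop:pair}
There are involutive subbundles $B\subseteq A\subseteq TM$, with $A/B$ of rank $2k$, and a closed current $C$ for $A$ such that $C(s_k(A/B))\neq0$.
\end{proposition}

\begin{proof}
Equip $X_0=Y\times D^2\times\R$ with the family $Y_u$, constant along the disc $D^2$. Each boundary copy of $Y$ in $R$ or $R'$ carries a family $Y_{h(u)}$. Here $h$ is one of the maps $u$, $u/4$, $(u+j)^2$, and it is an open embedding of the parameter interval $I$ into $\R$. For these boundary copies, choose open arcs $\gamma\colon(0,1)\to\partial D^2$ with pairwise disjoint closures. Embed the boundaries of $R\times(0,1)\times\R$ and of $R'\times(0,1)\times(0,\infty)$ in $\partial X_0$ by
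\[
Y\times(0,1)\times I\to\partial X_0,\qquad(y,s,u)\mapsto(y,\gamma(s),h(u)).
\]
Delete the rest of $\partial X_0$, and glue. Manifolds have now been glued along their entire boundaries, so the result is a Hausdorff manifold $X$.

The families combine to a smooth structure on $X$ with transition germs of the form $(u,y)\mapsto(h(u),g(u,y))$ on $\R\times\R^q$. By (H3), it is induced by a foliation with such transition maps on a manifold $M\supseteq X$. In its transverse coordinates $(u,y)$, set
\[
A=\ker du,\qquad B=\ker du\cap\ker dy.
\]
These are well-defined involutive subbundles of $TM$, and $A/B$ restricts to the normal bundle on each member of the families.

Identify $Y_u$ with $Y\times\{0\}\times\{u\}\subseteq X$. Identify $R_u$ with the chain $R\times\{1/2\}\times\{u\}$, prolonged along radii of $D^2$ up to the centre, and similarly for $R'_\lambda$. These chains are tangent to $A$, and their boundaries are those of Lemma \ref{lem:relations}. For $\omega\in\Omega^{2q}(A)$, the function $\omega_R(u)=\int_{R_u}\omega$ is smooth and depends continuously on $\omega$. Define a continuous functional by
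\[
C(\omega)=\int_{R'_1}\omega-\sum_{j=0}^dn_j\,(\Delta^{-1}\omega_R)\bigl((1+j)^2\bigr).
\]

Suppose that $\omega=\mathbf d_A\eta$, and let $\phi(u)=\int_{Y_u}\eta$. This function is smooth on all of $\R$. Stokes' theorem gives $\omega_R=\Delta\phi$ and $\int_{R'_1}\omega=\sum n_j\phi((1+j)^2)$. Thus $C(\omega)=0$, and $C$ is closed.

Finally, choose a connection on $A/B$ for which the framing is parallel along $Y\times\{0\}\times\R$, and let $\omega$ be the associated form representing $s_k$. Then $\omega_R(u)=s_k[R_u]=0$ for all $u$. Hence $C(\omega)=s_k[R_1']\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Let $q\geq2$; the case $q=1$ is trivial. For each partition $I$ of each $k\leq q/2$, take the product of the pairs that Proposition \ref{prop:pair} gives for the parts of $I$. This product has codimension $2k$. Multiply it by $(T\R^{q-2k},0)$ to reach codimension $q$. Further products with pairs $(T\R^a,T\R^a)$, and with zero algebroids over Euclidean spaces, give all these pairs the same ranks and base dimension. None of these operations kills a Pontryagin class, as one sees by restricting to a slice.

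Let $(A,B)$ be the disjoint union of the resulting finitely many pairs. By Lemma \ref{lem:thom}, the map $\cP_q\to H^\bullet(A)$ is injective in degrees up to $2q$. It is zero in higher degrees by \cite[Theorem 3.1]{JL19}.
\end{proof}

\subsection{Application: infinitesimal ideal systems}
An \textbf{infinitesimal ideal system} $(F_M,J,\nabla)$ in $A$, see \cite{JoOr14}, consists of an involutive subbundle $F_M\subseteq TM$, a subbundle $J\subseteq A$ anchored in $F_M$, and a flat $F_M$-connection $\nabla$ on $A/J$. The sections of $A$ that are parallel modulo $J$ are required to normalise $\Gamma(J)$, to be closed under the bracket, and to be anchored to sections that are parallel for the Bott connection of $F_M$. If $J$ has corank $q$, then $\Pont^l_A(A/J)=0$ for $l>2q$ \cite[\S5.1]{JL19}. The ideal axioms impose nothing more on $A/J$.

\begin{corollary}\label{cor:ideals}
For every $q$ there is an infinitesimal ideal system with $J$ of corank $q$ such that the kernel of $P\mapsto P(A/J)\in H^\bullet(A)$ is exactly $\cP_q^{>2q}$.
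\end{corollary}

\begin{proof}
Take $B\subseteq A\subseteq TM$ as above, $F_M=J=B$, and the Bott connection on $A/B$. A section of $A$ is parallel exactly when it normalises $\Gamma(B)$. This gives the first and third conditions, and the Jacobi identity gives the second.
\end{proof}

\section{Foliations of class $C^2$}\label{sec:C2}

This section proves Theorem \ref{thm:C2} by an infinite repetition argument. The method goes back to Mather \cite{Mather71}, and Tsuboi \cite{Tsuboi85} developed it for foliated products of low regularity. It reaches class $C^2$ here because the torus $T$ has smaller dimension than $\R^q$.

\begin{proposition}\label{prop:swindle}
Every system $\xi$ of class $C^2$ satisfies $[\xi]=0$ in $H_{2q-1}(F\Gamma^2_q)$.
\end{proposition}

\begin{proof}
Let $h$ be a homothety with positive ratio that maps the support of a system into $Q$. Since $Q$ is convex, the isotopy extension theorem and Lemma \ref{lem:rules}(3) show that $h_*$ does not change the class of the system. It can therefore be assumed that $\xi$ is supported in a closed cube $K\subseteq Q$.

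Choose an integer $n$ with $(n-1)^q>n^{d}$, which is possible since $d=q-1$, and choose $\delta$ with $1/n<\delta<1/(n-1)$. There are homotheties $h_0,h_1,\ldots,h_{n^d}$ of ratio $\delta$ that map $K$ to pairwise disjoint cubes in $K$. Consider the Banach space of $d$-tuples of $C^2$ vector fields on $\R^q$ that vanish outside $K$, with the norm $\sup|D^2\eta|$, and on it the operator
\[
\Theta\eta=\frac1n\sum_{j=1}^{n^d}h_{j*}\eta .
\]
One has $(h_{j*}\eta)(y)=\delta\,\eta(h_j^{-1}y)$, and the summands have disjoint supports. Hence $\Theta$ has norm at most $1/(n\delta)<1$, and the series
\[
\eta=\sum_{l\geq0}\Theta^l(h_{0*}\xi)
\]
converges in the $C^2$ topology. Its terms are systems with pairwise disjoint supports, so $\eta$ is a system of class $C^2$. It satisfies $\eta=h_{0*}\xi+\Theta\eta$, and Lemma \ref{lem:rules} gives
\[
[\eta]=[h_{0*}\xi]+\sum_{j=1}^{n^d}[h_{j*}(\eta/n)]=[\xi]+n^d[\eta/n]=[\xi]+[\eta].\qedhere
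\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C2}]
By Proposition \ref{prop:swindle} and Corollary \ref{cor:criterion}, the class $s_j$ is non-zero on $B\Gamma^2_{2j}$ for every $j\geq 1$. By Lemma \ref{lem:thom}, each non-zero polynomial of degree $4k$ is then non-zero on a product of structures of total codimension $2k$. It is thus non-zero on $B\Gamma^2_q$ for all $q\geq2k$. The vanishing above degree $2q$ is Bott's theorem in class $C^2$, see \cite[Theorem 2.1]{Hurder24}.
\end{proof}

\section{Smooth foliations}\label{sec:smooth}

This section proves Theorem \ref{thm:smooth}. In general, the rotation system is switched off with the help of one more transverse direction. In codimension four, a symmetry of the cross-ratio makes this direction unnecessary.

\subsection{One additional transverse direction}

\begin{proposition}\label{prop:plusone}
The class $s_k$ is non-zero on $B\Gamma^\infty_{2k+1}$.
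\end{proposition}

\begin{proof}
The family $Y(\beta(s)\zeta)$, for $s\in[-1,1]$, is a framed structure of codimension $q+1$ on $Y\times[-1,1]$. The function $\beta$ is constant near $\pm1$, so the two ends are the images of $Y(0)$ and $Y(\zeta)$ in $F\Gamma^\infty_{q+1}$. Apply Corollary \ref{cor:criterion}.
\end{proof}

\subsection{Codimension four}
Now let $q=4$, so that $m=2$ and $d=3$. Let $\cO$ be the local ring of germs at the origin of smooth functions of $a\in\R^3$. Write $\rot(s)\in\SO(2)$ for the rotation by the angle $2\pi s$. The next proof uses the standard resolution by configurations on the projective line; see \cite{DuSa82,PaSa83} for the case of fields.

\begin{lemma}\label{lem:klein}
The homomorphism $\Z^3\to\SL_2(\cO)$, $n\mapsto\rot(n\cdot a)$, maps the fundamental class of $T=B\Z^3$ to zero in the homology of the discrete group $\SL_2(\cO)$.
\end{lemma}

\begin{proof}
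Let $G=\PGL_2(\cO)$ act on $\Q^-=\Q$ by the sign of the determinant at the origin. The kernel of this character is $\SL_2(\cO)/\{\pm1\}$. Hence $H_3(G;\Q^-)$ is the $(-1)$-eigenspace of conjugation by $\diag(1,-1)$ on $H_3(\SL_2(\cO))$. This conjugation inverts the rotations, so the class in question lies in that eigenspace. It suffices to prove that $H_3(G;\Q^-)=0$.

Let $C_n$ be the rational vector space generated by the $(n+1)$-tuples in $\mathbb P^1(\cO)$ with pairwise distinct values at the origin, modulo permutations acting by their sign. Any finite set of tuples can be coned off by a constant point, so $C_\bullet$ is a resolution of $\Q$. This gives a spectral sequence
\[
E^1_{n,j}=H_j(G;C_n\otimes\Q^-)\ \Rightarrow\ H_{n+j}(G;\Q^-).
\]
The module $C_n$ is a direct summand of the permutation module on ordered tuples. For $n\geq2$, the group $G$ acts freely on ordered tuples, so $E^1_{n,j}=0$ for $j>0$.

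For $n=0$ and $n=1$ it acts transitively, with stabilisers $\cO\rtimes\cO^*$ and $\cO^*$. The groups $H_i(\cO^*;\Lambda^j_\Q\cO\otimes\Q^-)$ all vanish. Indeed, the elements of an abelian group act trivially on its homology, while $2$ acts on the coefficients by $2^j$, and $-1$ acts on them by $-1$ when $j=0$. By Shapiro's lemma and the Hochschild--Serre spectral sequence, $E^1_{0,j}=E^1_{1,j}=0$ for all $j$.

Thus $H_3(G;\Q^-)$ is a subquotient of $(C_3\otimes\Q^-)_G$. This space is spanned by the tuples $(y_0,y_1,y_2,y_3)$ whose values at the origin are cyclically ordered. The cross-ratio is invariant under double transpositions, so some $g\in G$ exchanges $y_0$ with $y_1$ and $y_2$ with $y_3$. This permutation is even and reverses the cyclic order. Hence $g$ fixes the tuple in $C_3$ and acts by $-1$ on $\Q^-$, and the tuple is zero in the coinvariants.
\end{proof}

\begin{lemma}\label{lem:euler}
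There are a finite complex $X$, a map $X\to\R^2$, a class $\mu\in H_6(X)$ and an oriented plane bundle $L\to X$ with $e(L)^3(\mu)\neq0$, such that $L$ is defined by a cocycle of germs of smooth maps $\R^2\to\SL_2(\R)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:klein}, there is a finite $4$-complex $K\supseteq T$ in which $T$ bounds a rational chain $c$, and such that the homomorphism extends to $\pi_1(K)\to\SL_2(\cO)$. Since $\pi_1(K)$ is finitely presented, this extension comes from a homomorphism to $C^\infty(U,\SL_2(\R))$, for a ball $U\subseteq\R^3$ around the origin. It defines a plane bundle over $K\times U$. Over $T\times U$ this bundle is trivialised, with distinguished local frames $\rot(t\cdot a)$. The cube of its relative Euler class lies in $H^6(K\times U,T\times U)=0$.

Choose an integer $n\geq 1$ such that $f/n=(f_1,f_2,f_3)/n$ maps $\Sigma$ into $U$, and pull the bundle back to $K\times\Sigma$. Attach the manifold $V$ of Lemma \ref{lem:V} by
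\[
\partial V=T\times\Sigma\to K\times\Sigma,\qquad(t,y)\mapsto(nt,y).
\]
The trivialisations and the local frames $\rot(t\cdot f)$ of the two bundles agree under this map. This gives a complex $X$ with a bundle $L$ of the required kind, where the map to $\R^2$ is the composition of $X\to\Sigma$ with $x$. The chain $V-n^3\,c\times\Sigma$ is a cycle. Its second term contributes nothing to $e(L)^3$, and its first term contributes $\pm3!$.
\end{proof}

\begin{proposition}\label{prop:four}
The class $s_2$ is non-zero on $B\Gamma^\infty_4$.
\end{proposition}

\begin{proof}
The proof compares two discs with smooth actions of $\SL_2(\R)$. The first is $D_1=\{|z|<3\}$ with the action \eqref{eq:action}. On its collar $S^1\times(1,3)$, the group acts on the first factor only.

The second is obtained from the closed hyperbolic disc by the flattening trick of Muller and Tsuboi, see \cite{Tsuboi84}. Near the boundary $\R P^1\times\{0\}$, the action has the form $(\theta,y)\mapsto(\alpha,yb)$, where $\alpha$ and $b>0$ are smooth functions of $(g,\theta,y)$. In the coordinate $s$ given by $y=\exp(-\exp(1/s))$, the second component becomes
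\[
s\mapsto\frac{s}{1+s\log\bigl(1-e^{-1/s}\log b\bigr)}.
\]
Hence the action is infinitely tangent along $s=0$ to $(\theta,s)\mapsto(g\theta,s)$. It extends smoothly by this formula to a collar $\R P^1\times(-2,0]$. Call the resulting open disc $D_2$.

The map $(v,r)\mapsto([v],r-3)$ is an equivariant local diffeomorphism from the collar of $D_1$ to that of $D_2$. Let $F$ be the space obtained by attaching the closed disc in $D_1$ bounded by $r=2$ to the closed disc in $D_2$ bounded by $s=-1$, using this double covering of the boundary circles. Then $F$ is covered by two invariant open sets with equivariant maps to $D_1$ and $D_2$, which are related on the overlap by the local diffeomorphism.

Take $X$, $L$ and $\mu$ from Lemma \ref{lem:euler}, and let $Z\to X$ be the bundle with fibre $F$ associated to $L$. It carries a $\Gamma_4^\infty$-structure with local maps to $\R^2\times D_1$ and $\R^2\times D_2$. The normal bundle is $\R^2\oplus\nu$, where $\nu$ is an orientable plane bundle that is trivialised along the gluing locus by the tangent direction of the circles.

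Reduce the structure group of $L$ topologically to $\SO(2)$. The two parts of $Z$ become the disc bundles of $L$ and $L^{\otimes2}$. On each of them, the relative Euler class of $\nu$ is the Thom class up to sign. Let $\mu_1$ and $\mu_2$ be the relative classes of degree $8$ that correspond to $\mu$ under the two Thom isomorphisms. The fibrewise double covering maps $\partial\mu_1$ to $2\,\partial\mu_2$, so $\mu_1-2\mu_2$ comes from a class in $H_8(Z)$. On this class, $s_2=e(\nu)^4$ takes the value
\[
\pm e(L)^3(\mu)\pm2\,\bigl(2e(L)\bigr)^3(\mu)=(\pm1\pm16)\,e(L)^3(\mu)\neq0.\qedhere
\]
\end{proof}

\subsection{Products}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Part (1) consists of Propositions \ref{prop:plusone} and \ref{prop:four}. In addition, $s_1\neq0$ on $B\Gamma_2^\infty$, because $F\Gamma^\infty_2$ is $3$-connected \cite{Thurston74}. Thus $s_j$ is detected in codimension $2j$ for $j\leq2$, and in codimension $2j+1$ for $j\geq3$. A partition of $k$ has at most $\lfloor k/3\rfloor$ parts that are at least $3$. By Lemma \ref{lem:thom}, each non-zero polynomial of degree $4k$ is therefore detected in codimension at most $2k+\lfloor k/3\rfloor$. This proves (2).

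The inequality $q\geq2k+\lfloor k/3\rfloor$ holds whenever $4k\leq12q/7$. For $q\leq5$ and $q=7,9,11$ it holds for all $k\leq q/2$, and Bott's theorem completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bott70} R.~Bott, \emph{On a topological obstruction to integrability}, Proc. Sympos. Pure Math. XVI, Amer. Math. Soc., 1970, 127--131.

\bibitem{DuSa82} J.~L.~Dupont and C.-H.~Sah, \emph{Scissors congruences, II}, J. Pure Appl. Algebra \textbf{25} (1982), 159--195.

\bibitem{Fernandes02} R.~L.~Fernandes, \emph{Lie algebroids, holonomy and characteristic classes}, Adv. Math. \textbf{170} (2002), 119--179.

\bibitem{Haefliger71} A.~Haefliger, \emph{Homotopy and integrability}, Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971, 133--163.

\bibitem{Haefliger79} A.~Haefliger, \emph{Differentiable cohomology}, Differential Topology (Varenna, 1976), Liguori, 1979, 19--70.

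\bibitem{Hurder24} S.~Hurder, \emph{Rigid secondary characteristic classes}, arXiv:2403.09371.

\bibitem{JL19} M.~Jotz Lean, \emph{Obstructions to representations up to homotopy and ideals}, arXiv:1905.10237.

\bibitem{JoOr14} M.~Jotz Lean and C.~Ortiz, \emph{Foliated groupoids and infinitesimal ideal systems}, Indag. Math. \textbf{25} (2014), 1019--1053.

\bibitem{Lawson74} H.~B.~Lawson, \emph{Foliations}, Bull. Amer. Math. Soc. \textbf{80} (1974), 369--418.

\bibitem{Mather71} J.~N.~Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology \textbf{10} (1971), 297--298.

\bibitem{MiSt74} J.~W.~Milnor and J.~D.~Stasheff, \emph{Characteristic classes}, Princeton University Press, 1974.

\bibitem{Nariman22} S.~Nariman, \emph{On flat manifold bundles and the connectivity of Haefliger's classifying spaces}, arXiv:2202.00052.

\bibitem{NY25} S.~Nariman and M.~Yazdi, \emph{Problem list on foliations and diffeomorphism groups}, arXiv:2503.18274.

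\bibitem{PaSa83} W.~Parry and C.-H.~Sah, \emph{Third homology of $\SL(2,\R)$ made discrete}, J. Pure Appl. Algebra \textbf{30} (1983), 181--209.

\bibitem{Thurston74} W.~Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

\bibitem{Tsuboi81} T.~Tsuboi, \emph{On $2$-cycles of $B\mathrm{Diff}(S^1)$ which are represented by foliated $S^1$-bundles over $T^2$}, Ann. Inst. Fourier \textbf{31} (1981), no.~2, 1--59.

\bibitem{Tsuboi84} T.~Tsuboi, \emph{$\Gamma_1$-structures avec une seule feuille}, Ast\'erisque \textbf{116} (1984), 222--234.

\bibitem{Tsuboi85} T.~Tsuboi, \emph{On the homology of classifying spaces for foliated products}, Adv. Stud. Pure Math. \textbf{5} (1985), 37--120.

\bibitem{Tsuboi89} T.~Tsuboi, \emph{On the foliated products of class $C^1$}, Ann. of Math. \textbf{130} (1989), 227--271.

\end{thebibliography}

\end{document}
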